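\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Fl}{\mathcal{F}\!\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\La}{\Lambda}
\newcommand{\uL}{\underline{\Lambda}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbb T}
\newcommand{\tx}{\mathbin{\tilde\times}}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\rpot}[1]{(\!(#1)\!)}
\newcommand{\nv}{\mathrm{naive}}
\newcommand{\Pl}{\mathrm{Pl}}

\begin{document}
\title{A moduli description of the local models of PEL type}
\author{Claude}
\date{Autonomous unpublished manuscript}

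\begin{abstract}
We show that the moduli problem of Rapoport and Zink for local models of PEL type becomes flat after adding a linear condition on the top exterior power of the Hodge filtration. This holds for all PEL data and all lattice chains in residue characteristic $p>2$, with no restriction on the ramification. A variant describes the local models of Weil-restricted classical groups for arbitrary cocharacters. The main step is that, on affine Schubert varieties of classical groups, the Pl\"ucker coordinates span the sections of the determinant line bundle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rapoport and Zink \cite{RZ96} attach to a PEL datum a projective scheme defined by linear algebra, now called the naive local model, and they conjectured that it is flat. G\"ortz \cite{Go01,Go03} proved this for unramified data of types A and C, while Pappas \cite{Pa00} showed that it fails in general. The local model is therefore defined as a flat closure. Its geometry is well understood by the work of Pappas--Zhu \cite{PZ13} and Levin \cite{Lev16}, but a flat closure has no evident functor of points. Finding conditions which cut it out is a long-standing problem, cf.~\cite{PR09} and the survey \cite{PRS13}. We solve this problem for all PEL data when $p>2$.

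Previous answers concern particular groups. Pappas and Rapoport studied Weil restrictions of $\mathrm{GL}_n$ and $\mathrm{GSp}_{2l}$ in \cite{PR03,PR05}, and their conjectural description for $\mathrm{GL}_n$ was established in \cite{MWY21}. In \cite{PR09} they introduced the spin condition, whose flatness for split even orthogonal groups is proved in \cite{Ya}. Smithling \cite{Sm15} strengthened the spin condition for ramified unitary groups; see \cite{Luo} for flatness results. For general groups, a description on the level of v-sheaves, which does not detect nilpotents, is proposed in \cite{LRVW}. We do not know of an earlier flat moduli description for Weil restrictions of ramified unitary or orthogonal groups along arbitrary ramified extensions. Our condition is modelled on those of \cite{PR09,Sm15}.

\subsection{Formulation of the main result}
Let $p>2$. Fix a PEL datum over $\Q_p$ as in \cite[Ch.~3]{RZ96}. It consists of a semisimple algebra $B$ with involution $*$, a $*$-stable maximal order $\cO_B$, a $B$-module $V$ with a compatible perfect alternating form, a self-dual multichain $\cL$ of $\cO_B$-lattices in $V$, and a cocharacter $\mu$ of the similitude group with weights $0,1$ and multiplier of weight $1$. Data of EL type are allowed as well.

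Let $X_\mu\subset\mathrm{Grass}(d,V)$ be the orbit of the weight $0$ space of $\mu$ under the neutral component of the similitude group, and let $E$ be its field of definition. The naive local model $M^\nv$ over $\cO_E$ classifies families of $\cO_B$-stable direct summands $\cF_\La\subset\La\otimes_{\Z_p}R$, $\La\in\cL$, which are compatible with inclusions, periodicity and duality, and which satisfy Kottwitz's determinant condition \cite[Def.~3.27]{RZ96}.

Let $W_\mu\subset\bigwedge^d V_E$ be the linear span of $X_\mu$ in its Pl\"ucker embedding, and put
\[
W_\La=W_\mu\cap\textstyle\bigwedge^d(\La\otimes_{\Z_p}\cO_E).
\]
We define $M^\Pl\subset M^\nv$ to be the closed subscheme given by the \emph{Pl\"ucker condition}
\begin{equation}\label{P}
\textstyle\bigwedge^d_R\cF_\La\subset W_\La\otimes_{\cO_E}R\qquad\text{for all }\La\in\cL .
\end{equation}

\medskip
\noindent\textbf{Main Theorem.} \emph{The scheme $M^\Pl$ is flat over $\cO_E$ with generic fiber $X_\mu$. In other words, it is the scheme theoretic closure of $X_\mu$ in $M^\nv$. It is normal, and its special fiber is geometrically reduced.}
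\medskip

The space $W_\mu$ is the irreducible subrepresentation generated by any one of the Pl\"ucker lines of $X_\mu$. For a split even orthogonal group it is one half of the middle exterior power, and \eqref{P} is the spin condition. For ramified unitary groups, \eqref{P} implies Smithling's condition. We make no claim about the flatness of the latter.

\subsection{Other results}
The Main Theorem is deduced from two results of wider scope.

\subsubsection{Pl\"ucker coordinates}
Let $k$ be algebraically closed of characteristic $p>2$. Let $H$ be a special linear, symplectic, spin or special unitary group over $k\rpot u$. Let $L$ be a member of a self-dual lattice chain in its standard representation, and let $P$ be the stabilizer of $L$. The affine flag variety $\Fl_P$ carries a determinant line bundle $\cD$, cf.~\S\ref{notation}.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $X\subset\Fl_P$ be a finite union of Schubert varieties. Then $H^0(X,\cD)$ is spanned by Pl\"ucker coordinates, and $X$ is the scheme theoretic intersection of $\Fl_P$ with the linear span of $X$.}
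\medskip

For $\mathrm{SL}_n$, results of this kind go back to \cite{KLMW}. In characteristic $0$ the first assertion follows from the irreducibility of highest weight modules. In characteristic $p$ these modules are often reducible, and this is the main difficulty.

\subsubsection{Arbitrary cocharacters}
Let $K/F$ be a totally ramified extension of $p$-adic fields, possibly wild. Let $G_0$ be a general linear group, or a connected symplectic, orthogonal or ramified unitary similitude group over $K$, in the normal form of \S\ref{setup}. Let $\cL$ be a self-dual lattice chain, and let $\mu$ be any geometric cocharacter of $\mathrm{Res}_{K/F}G_0$. In Definition \ref{functor} we introduce a functor $N_\mu$ of lattice chains subject to a Pl\"ucker condition.

\medskip
\noindent\textbf{Theorem B.} \emph{The local model $M_\mu$ of Pappas--Zhu and Levin represents $N_\mu$.}
\medskip

Odd orthogonal groups and non-minuscule cocharacters are included. Exceptional groups and the prime $2$ are not treated.

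\subsection{Overview}
In \S\ref{sec2} we collect facts about affine flag varieties of classical groups. In \S\ref{sec3} we use $\mathbb G_m$-actions to separate connected components and to increase the rank of the group. Theorem A is proved in \S\ref{sec4}, Theorem B in \S\ref{sec5}, and the Main Theorem in \S\ref{sec6}.

\subsection{Conventions}
Throughout, $p>2$ and $k$ is algebraically closed of characteristic $p$. Unions of Schubert varieties are finite and carry the reduced structure. Artinian local $k$-algebras have residue field $k$.

\section{Affine flag varieties of classical groups}\label{sec2}

\subsection{Notation}\label{notation}
We consider four cases (GL), (Sp), (O), (U). Put $v=u$ in the first three and $v^2=u$ in case (U). Let $V^\flat=k\rpot v^n$. Except in case (GL), it carries a form $\phi$ which is alternating, symmetric or hermitian, respectively. Up to scaling $\phi$, there is a basis $e_1,\dots,e_n$ in the following \emph{normal form}. The Gram matrix is antidiagonal with entries $\pm1$, except that in case (O) with $n$ even the middle $2\times2$ block may instead be $\mathrm{diag}(1,-u)$.

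Let $H$ be the simply connected cover of the $k\rpot u$-group of isometries of determinant $1$. If the latter is a torus, we put $H=1$. In case (GL) we put $H=\mathrm{SL}_n$ and ignore all references to $\phi$ and to duality.

The dual of a $k\pot v$-lattice $L$ is denoted $L^\vee$. A \emph{self-dual chain} is a non-empty, totally ordered set of lattices which is stable under $v^{\pm1}$ and under duality. A lattice $L$ belongs to some self-dual chain if and only if
\begin{equation}\label{vertex}
L\subset v^{-a}L^\vee\subset v^{-1}L\qquad\text{for some }a\in\Z.
\end{equation}
A lattice is \emph{diagonal} if it is spanned by multiples of the $e_i$.

We use the following facts from \cite{BT}. Every self-dual chain $L_\bullet$ is conjugate under $H(k\rpot u)$ to a diagonal one. Its stabilizer $P$ is a parahoric subgroup, and the Lie algebra of the parahoric group scheme is the stabilizer of $L_\bullet$ in $\mathrm{Lie}\,H$. Thus $g\mapsto gL_\bullet$ is injective on points and on tangent spaces of $\Fl_P$. It is therefore a closed immersion on each Schubert variety.

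Lattices lying between two fixed lattices $L^-\subset L^+$ are points of a Grassmannian of $L^+/L^-$. We write $[L]$ for the Pl\"ucker line of $L$, and $\cD$ for the ample Pl\"ucker line bundle. A \emph{Pl\"ucker section} is a linear combination of Pl\"ucker coordinates. Enlarging $L^+/L^-$ induces a linear embedding of Pl\"ucker spaces. Hence these notions, as well as linear spans, do not depend on $L^\pm$. They are respected by $\mathrm{GL}(V^\flat)$ and by $L\mapsto L^\vee$.

\subsection{Schubert varieties}
Fix an Iwahori subgroup $I$, and let $P,P'\supset I$ be parahoric. Let $S\subset\Fl_P$ be a Schubert variety, and let $Z\subset\Fl_{P'}$ be a $P$-stable Schubert variety. Their twisted product is the closed subvariety
\[
S\tx Z=\{(gP,gz)\mid gP\in S,\ z\in Z\}\subset\Fl_P\times\Fl_{P'}.
\]
Any product $S\times S'$ of Schubert varieties is contained in $S\tx Z$ for large $Z$. The next proposition collects results of \cite{Ma88} and \cite[\S\S6--10]{PR08}.

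\begin{prop}\label{facts}
i\textup{)} The ind-scheme $\Fl_P$ is the colimit of its Schubert varieties, and these are normal. If $f$ is the projection of a Schubert variety onto its image in a coarser flag variety, then $f_*\cO=\cO$.\smallskip\\
ii\textup{)} The variety $S\tx Z$ is Frobenius split, compatibly with all $S_0\tx Z_0$ for Schubert varieties $S_0\subset S$ and $P$-stable Schubert varieties $Z_0\subset Z$.\smallskip\\
iii\textup{)} Let $H$ be absolutely almost simple. The Schubert varieties agree with those of the corresponding affine Kac--Moody algebra. Let $P$ be maximal with fundamental weight $\omega$, and let $\cO(1)$ be the line bundle of degree $1$ on the Schubert curve. Then $\mathrm{colim}_S\,H^0(S,\cO(1))^*$ is the Weyl module $V(\omega)_k=V(\omega)_\Z\otimes k$.
\end{prop}

Part ii) is obtained by pushing forward the splitting of the Demazure variety of a concatenation of two reduced words. Recall from \cite[\S1.2]{BrKu} that unions and scheme theoretic intersections of compatibly split subschemes are compatibly split, hence reduced. Moreover, sections of an ample line bundle on such a subscheme extend to the ambient variety. The following argument is due to Ramanathan \cite{Ra87}.

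\begin{lem}\label{linear}
Let $X\subset S$ be a union of Schubert varieties, and let $\cD$ be ample on $\Fl_P$. Then $X$ is the zero scheme in $S$ of the sections of $\cD$ which vanish on $X$.
\end{lem}
\begin{proof}
Choose $Z$ with $S\times S\subset T:=S\tx Z$. The subschemes $A=X\tx Z$ and $\Delta=S\tx\{P\}\simeq S$ are compatibly split, and $A\cap\Delta=X$. Let $m\geq1$, and let $s$ be a section of $\cD^{m+1}$ on $\Delta$ which vanishes on $X$. It glues with the zero section on $A$, and the result extends to a section of $\cD\boxtimes\cD^m$ on $T$. Restricting to $S\times S$, we see that $s$ lies in the image of $H^0(S,\mathcal I_X\otimes\cD)\otimes H^0(S,\cD^m)$. For large $m$ the sections $s$ cut out $X$.
\end{proof}

\subsection{Deformations of lattice chains}

\begin{lem}\label{deform}
Let $L_\bullet$ be a self-dual chain, and let $R$ be an Artinian local $k$-algebra. Let $\cE_\bullet$ be a chain of free $R\pot v$-lattices in $V^\flat\otimes R$ which lifts $L_\bullet$ compatibly with inclusions, multiplication by $v$ and duality. Assume that $\det\cE_i=\det L_i\otimes R$ for all $i$. Then $\cE_\bullet=h(L_\bullet\otimes R)$ for some $h\in H(R\rpot u)$.
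\end{lem}
\begin{proof}
The quotients of the chain $\cE_\bullet$ are $R$-flat, because the inclusions remain injective modulo the maximal ideal $\mathfrak m$. Lifting a basis adapted to $L_\bullet$ gives $g\in\mathrm{GL}_n(R\rpot v)$ with $g\equiv1\bmod\mathfrak m$ and $\cE_\bullet=g(L_\bullet\otimes R)$. By assumption $\det g\in R\pot v^\times$. After rescaling a basis vector, $\det g=1$. This settles case (GL).

In the other cases let $\theta(g)=(g^*)^{-1}$, where $g^*$ is the adjoint of $g$. By self-duality, $c=g^{-1}\theta(g)$ stabilizes $L_\bullet\otimes R$. We have $\theta(c)=c^{-1}$. Since $c\equiv1\bmod\mathfrak m$, its order $q$ is a power of $p$. Put $b=c^{(q+1)/2}$. Then $b^2=c$, and $\theta(gb)=gcb^{-1}=gb$. So $gb$ is an isometry of determinant $1$ which is congruent to $1$. If the group of such isometries is semisimple, then $H$ is an \'etale cover of it, and $gb$ lifts to $H$.

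The only case where this group is a non-trivial torus is (O) with $n=2$. In that case we read the lemma with the torus in place of $H$; the case is treated separately in \S\ref{proofB}.
\end{proof}

\section{Actions of $\mathbb G_m$ on lattices}\label{sec3}

\subsection{Connected components}
Self-dual chains with given determinants may form several $H(k\rpot u)$-orbits. Linear equations separate them.

\begin{lem}\label{components}
Let $(L_i)_{i\in\Z}$ and $(L'_i)_{i\in\Z}$ be self-dual chains, numbered in decreasing order, with $vL_i=L_{i+r}$ and $vL'_i=L'_{i+r}$. Assume that for every $i$ the line $[L'_i]$ lies in the span of the lines $[hL_i]$, $h\in H(k\rpot u)$. Then the two chains are conjugate under $H(k\rpot u)$.
\end{lem}
\begin{proof}
Conjugating each chain separately, we may assume that both are diagonal. Let $m_a$ be the largest $i$ with $e_a\in L'_i$, and let $\mathbb G_m$ act on $V^\flat$ by
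\[
\chi(t)(v^je_a)=t^{rj+m_a}v^je_a .
\]
Then $L'_i$ is topologically spanned by the basis vectors of weight $\geq i$. Write $(L_i')^\vee=L'_{c-i}$. If $\phi(e_a,e_b)=\pm v^\epsilon$, this identity gives $m_a+m_b-r\epsilon=c+r-1$. So $\chi(t)$ preserves $\phi$ up to a scalar and the substitution $v\mapsto t^rv$. In particular it normalizes $H(k\rpot u)$. Since it fixes $L_\bullet$, it preserves the orbit $\Omega$ of $L_\bullet$.

Let $p_i$ be the unique Pl\"ucker coordinate, in the basis $v^je_a$, which does not vanish at $L'_i$. By assumption $p_i(hL_i)$ is not identically zero. As $\Omega$ is an increasing union of irreducible varieties, there is $z_\bullet\in\Omega$ with $p_i(z_i)\neq0$ for $0\leq i<r$. Thus $z_i$ is the graph of a map from the space of weights $\geq i$ to the space of weights $<i$. It follows that $\chi(t)z_\bullet\to L'_\bullet$ as $t\to\infty$. The chains $\chi(t)z_\bullet$ form a bounded subset of $\Omega$, so they lie in one Schubert variety. Hence so does their limit.
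\end{proof}

\subsection{Passing to a Levi subgroup}
Say that $(V^\flat,L)$ \emph{has property} (S) if on every Schubert variety in the orbit of $L$, every section of $\cD$ is a Pl\"ucker section. This does not depend on the Iwahori subgroup. By Proposition \ref{facts} ii), it implies the same statement for unions of Schubert varieties.

Let $V''=\langle e,e'\rangle$ be a hyperbolic plane, or just a plane in case (GL). With $a$ as in \eqref{vertex}, put $L''=\langle e,v^{-a}e'\rangle$. Then $L\oplus L''$ satisfies \eqref{vertex} in $V^\flat\oplus V''$.

\begin{lem}\label{levi}
If $(V^\flat\oplus V'',L\oplus L'')$ has property \textup{(S)}, then so does $(V^\flat,L)$.
\end{lem}
\begin{proof}
Let $H'$ be the group attached to $V^\flat\oplus V''$, with diagonal torus $T'$. Let $\chi$ be a cocharacter of $T'$ which is trivial on $V^\flat$ and has weights $2,-2$ on $e,e'$. Its centralizer is a Levi subgroup with derived group $H$. Let $U^+$ (resp.~$U^-$) be the unipotent group which $\chi(t)$ contracts as $t\to0$ (resp.~$t\to\infty$).

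Let $X=\overline{Ix}$ be a Schubert variety, where $x$ is a diagonal lattice and $I$ belongs to the diagonal apartment. Embed $X$ into the flag variety of $H'$ by adding $L''$. It is then fixed pointwise by $\chi$, so its Pl\"ucker lines all have the same $\chi$-weight $w$.

Choose an Iwahori subgroup $I'$ of $H'(k\rpot u)$ with Iwahori decomposition
\[
I'=I'_+\cdot I\,T'_0\cdot I'_-,
\]
where $I'_\pm\subset U^\pm(k\rpot u)$ and $T'_0$ is the parahoric subgroup of $T'$. The pointwise stabilizer of $X$ is open. After conjugating $I'$ by a suitable power of $\chi(u)$, we may therefore assume that $I'_-$ fixes $X$ pointwise. Then the Schubert variety $X'=\overline{I'x}$ is the closure of $I'_+X$.

For $g\in I'_+$ and $y\in X$ we have $\chi(t)gy\to y$ as $t\to0$. So the weight $w$ component of $[gy]$ is $[y]$. The linear projection onto the weight $w$ space thus defines a rational map $\rho\colon X'\dashrightarrow X$. It is defined along $X$, it is the identity there, and $\rho^*\cD=\cD$.

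Let $s\in H^0(X,\cD)$. Some power $s^m$ is a polynomial in the Pl\"ucker coordinates, so $(\rho^*s)^m$ is regular on $X'$. Since $X'$ is normal, $\rho^*s$ is regular. By assumption it is a Pl\"ucker section, and hence so is its restriction $s$.
\end{proof}

The description of the flag variety of a Levi subgroup by means of fixed points and attractors is familiar from the theory of constant terms, cf.~\cite[\S5]{HR20}.

\section{Pl\"ucker coordinates on Schubert varieties}\label{sec4}

We now prove Theorem A. Its second assertion follows from the first and Lemma \ref{linear}, so we need to establish property (S). Lemma \ref{levi} allows us to increase $n$ by $2$. As $p$ is odd, we may assume throughout this section that
\begin{equation}\label{large}
n\geq9\quad\text{and}\quad p\nmid n.
\end{equation}

\subsection{Linear and symplectic groups}
For $c\in\Z$ put $\mathrm{res}(c)=c\bmod n$ in case (GL). In case (Sp), with $n=2l$, let $\mathrm{res}(c)\in\{0,\dots,l\}$ be defined by $c\equiv\pm\mathrm{res}(c)\bmod n$. These residues label the nodes of the diagram $A^{(1)}_{n-1}$, resp.~$C_l^{(1)}$. Fix $\kappa\in\Z$ and put $\omega=\omega_{\mathrm{res}(\kappa)}$. A box of content $c$ in a Young diagram is given the residue $\mathrm{res}(\kappa+c)$. We write $f_i$ for the lowering operators and $v_\omega$ for the highest weight vector.

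\begin{prop}\label{KLR}
For each partition $\lambda$ there is a linear form $\ell_\lambda$ on $V(\omega)_\Z$ whose value on $f_{i_m}\cdots f_{i_1}v_\omega$ is the number of standard tableaux of shape $\lambda$ with residue sequence $(i_1,\dots,i_m)$. These forms span the graded dual of $V(\omega)_\Z$ over $\Z$.
\end{prop}
\begin{proof}
By Kang--Kashiwara \cite{KK12}, the graded dual of $V(\omega)_\Z$ is the Grothendieck group of finite dimensional modules over the cyclotomic quiver Hecke algebras of weight $\omega$. The value of a module $D$ on $f_{i_m}\cdots f_{i_1}v_\omega$ is $\dim e(i_1,\dots,i_m)D$. By Evseev--Mathas \cite{EM24}, in types $A^{(1)}$ and $C^{(1)}$ these algebras are cellular, with cell modules indexed by partitions. The module attached to $\lambda$ has a basis indexed by the standard tableaux of shape $\lambda$, on which the idempotents $e(i_1,\dots,i_m)$ act according to the residue sequences. The decomposition matrix of a cellular algebra is unitriangular, so the cell modules generate the Grothendieck group.
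\end{proof}

Choose a topological $k$-basis $b_j$, $j\in\Z+\frac12$, of $V^\flat$ such that the lattices $L_c=\prod_{j<c}kb_j$ form the maximal chain fixed by $I$, with $L_c^\vee=L_{-c}$ in case (Sp). We may assume $L=L_\kappa$. After changing the signs of the $b_j$, the negative simple root subgroup $y_i(t)$ acts by
\[
b_{c-1/2}\longmapsto b_{c-1/2}+t\,b_{c+1/2}\qquad\text{if }\mathrm{res}(c)=i,
\]
and it fixes the other basis vectors. The Pl\"ucker coordinates $p_\lambda$ are indexed by partitions. Replacing $b_{c-1/2}$ by $b_{c+1/2}$ adds a box of content $c-\kappa$. Therefore
\[
p_\lambda\big(y_{i_m}(t_m)\cdots y_{i_1}(t_1)L\big)=\sum_{a_1,\dots,a_m\geq0}t_1^{a_1}\cdots t_m^{a_m}\,\ell_\lambda\big(f_{i_m}^{(a_m)}\cdots f_{i_1}^{(a_1)}v_\omega\big),
\]
an identity of polynomials with integer coefficients. For a reduced word, the points on the left are dense in the corresponding Schubert variety $X$. The bundle $\cD$ has degree $1$ on the Schubert curve. By Proposition \ref{facts} iii), every section of $\cD$ on $X$ is given by the right hand side, with $\ell_\lambda$ replaced by some element of the graded dual of $V(\omega)_k$. Property (S) now follows from Proposition \ref{KLR}.

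\subsection{Spinor coordinates}
We turn to the cases (O) and (U). With $a$ as in \eqref{vertex}, consider the $k$-bilinear form $\beta=\mathrm{Res}\,(v^a\phi\,dv)$, for which $L^\perp=v^{-a}L^\vee$. It is symmetric in case (O), and in case (U) if $a$ is odd. Put $j=\dim L^\perp/L$. Replacing $L$ by $vL^\perp$ does not affect (S), lowers $a$ by $1$, and changes $j$ to $n-j$. So we may assume that $\beta$ is symmetric, and that $j$ is even in case (O) with $n$ odd.

For $N\gg0$, let $\mathcal W=v^{-N}L^\perp/v^NL$, a finite dimensional quadratic space. A \emph{spinor variety} is a connected component $\bS$ of the variety of its maximal isotropic subspaces. It carries the line bundle $\cO(1)$ of the spinor embedding.

Let $L_1\supset L$ be the preimage of a maximal isotropic subspace of $L^\perp/L$. It is a lattice, because $v$ kills $L^\perp/L$. Its stabilizer $P_1$ is a maximal parahoric subgroup. Each Schubert variety $Y\subset\Fl_{P_1}$ lies in a spinor variety $\bS$ once $N$ is large.

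\begin{lem}\label{spinor}
The restriction map $H^0(\bS,\cO(1))\to H^0(Y,\cO(1))$ is surjective.
\end{lem}
\begin{proof}
The Schubert curve in $\Fl_{P_1}$ is a family of maximal isotropic subspaces in a subquotient of $\mathcal W$ of dimension $3$ or $4$. It is thus a line in $\bS$. By Proposition \ref{facts} iii), the duals of the restriction maps assemble to a non-zero map
\[
\sigma\colon V(\omega)_k\longrightarrow \Sigma^+:=\mathrm{colim}_N\,H^0(\bS,\cO(1))^*,
\]
and we must show that $\sigma$ is injective. Each minimal parahoric subgroup acts projectively on both sides, as one sees by truncating with a lattice which it fixes. So $\ker\sigma$ is stable under all divided powers of the Chevalley generators.

Suppose first that we are in case (U), or in case (O) with $n=2l$. The Kac--Moody type is $A^{(2)}_{n-1}$, resp.~$D_l^{(1)}$ or $D_l^{(2)}$. The node of $\omega$ is an end of a fork if $j$ is even, and an end node with a shortest root if $j$ is odd. Up to a diagram automorphism, $V(\omega)$ is therefore the basic representation. Brundan and Kleshchev \cite{BK02} computed the determinants of the Shapovalov form on the weight spaces of $V(\omega)_\Z$. In these types all their prime factors divide $2n$. By \eqref{large}, the form is non-degenerate on $V(\omega)_k$. So this module is simple, and $\sigma$ is injective.

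It remains to treat case (O) with $n$ odd. Here $j$ is even, so $L_1=L_1^\perp$. Thus $V^\flat=V_0\rpot u$ and $L_1=V_0\pot u$ for a quadratic space $V_0$ over $k$. The space $\Sigma^+$ is the even part of the Clifford module
\[
\Sigma(V_0)=\textstyle\bigwedge\big(u^{-1}V_0[u^{-1}]\big).
\]
For $\dim V_0$ of either parity, the same construction in characteristic $0$ yields $V(\omega)$, by \cite{Fr81,KP81}. So the source and target of $\sigma$ have the same graded dimension, and it suffices to prove that $\sigma$ is surjective.

Write $V_0=V_1\perp ke$. By the even dimensional case, applied to both families of maximal isotropic subspaces, $\Sigma^+(V_1)$ and $\Sigma^-(V_1)$ are simple highest weight modules for the loop group of $\mathrm{Spin}(V_1)$. They have different central characters. Since $\Sigma(V_0)=\Sigma(V_1)\otimes\Sigma(ke)$, the image of $\sigma$ has the form
\[
\big(\Sigma^+(V_1)\otimes\Phi^+\big)\oplus\big(\Sigma^-(V_1)\otimes\Phi^-\big),\qquad\Phi^\pm\subset\Sigma^\pm(ke),\quad 1\in\Phi^+ .
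\]
Let $\psi$ denote Clifford multiplication. The image is stable under the root vectors $\sum_{b+c=m}\psi(xu^b)\psi(eu^c)$, where $x\in V_1$ is isotropic and $m\in\Z$. Take their matrix coefficients in the first tensor factor between $1$ and the vectors of $u^{-1}V_1$, in both directions. This shows that $\Phi^+\oplus\Phi^-$ is stable under all $\psi(eu^c)$. It is therefore equal to $\Sigma(ke)$.
\end{proof}

\subsection{Orthogonal and unitary groups}
We deduce (S) by realizing $\cD$ as a direct summand of a product of two spinor bundles.

Let $m=\dim L/v^NL$. Let $\mathbb O$ be the connected component containing $L$ of the variety of isotropic $m$-planes in $\mathcal W$. For spinor varieties $\bS,\bS'$, consider
\[
q\colon\bT=\{(U,U_1,U_2)\in\mathbb O\times\bS\times\bS'\mid U\subset U_1\cap U_2\}\longrightarrow\mathbb O,
\]
and let $\mathcal N$ be the pullback to $\bT$ of $\cO(1)\boxtimes\cO(1)$. The fiber of the homogeneous bundle $q_*\mathcal N$ at $U$ is the tensor product of $\det U^*$ with two (half-)spin representations of $\mathrm{Spin}(U^\perp/U)$. Take $\bS\ni L_1$, and choose $\bS'$ so that these two representations are dual to each other; if $j=0$, take $\bS'=\bS$. Their dimension is a power of $2$, hence invertible in $k$. Thus
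\begin{equation}\label{summand}
\cD\ \text{is a direct summand of}\ q_*\mathcal N .
\end{equation}

Choose $L_2\in\bS'$ containing $L$, either equal to $L_1$ or meeting it in codimension $1$. Let $P_2$ be its stabilizer, and choose $I\subset P\cap P_1\cap P_2$. Let $Z_0=P_1P/(P\cap P_2)\subset\Fl_{P\cap P_2}$, and let $\bar Z_0$ be its image in $\Fl_{P_2}$. Both are $P_1$-stable Schubert varieties.

Now let $X\subset\Fl_P$ be a Schubert variety, and let $s\in H^0(X,\cD)$. The group $P$ acts transitively on each family of maximal isotropic subspaces of $L^\perp/L$. So for a large Schubert variety $Y\subset\Fl_{P_1}$ and for $N\gg0$, we have closed immersions
\[
q^{-1}(X)\subset Y\tx Z_0\subset\bT .
\]
Choose Schubert varieties $X'\subset\Fl_P$ and $Y'\subset\Fl_{P_2}$ containing the projections of $Y\tx Z_0$, and enlarge $N$ accordingly.

First extend $s$ to $X'$. By \eqref{summand} it then defines a section $\tilde s$ of $\mathcal N$ on $Y\tx Z_0$. By Proposition \ref{facts} i), $\tilde s$ descends to $Y\tx\bar Z_0\subset Y\times Y'$. Since $\cO(1)\boxtimes\cO(1)$ is ample on $\Fl_{P_1}\times\Fl_{P_2}$, Proposition \ref{facts} ii) shows that $\tilde s$ extends to a twisted product $Y\tx Z$ containing $Y\times Y'$. By Lemma \ref{spinor}, its restriction to $Y\times Y'$ extends to $\bS\times\bS'$.

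We conclude that $\tilde s$ is the restriction of a section of $\mathcal N$ on $\bT$. Projecting onto the summand \eqref{summand} gives a section of $\cD$ on $\mathbb O$ which restricts to $s$ on $X$. Finally, $H^0(\mathbb O,\cD)$ is a simple $\mathrm{SO}(\mathcal W)$-module because $p\neq2$, cf.~\cite[II.8.21]{Ja03}. So it consists of Pl\"ucker sections. This proves (S), and Theorem A follows.\qed

\section{Local models for classical groups}\label{sec5}

\subsection{The moduli problem}\label{setup}
Let $F/\Q_p$ be finite, and let $k$ be an algebraic closure of its residue field. Let $K/F$ be totally ramified of degree $e$, with uniformizer $\varpi$ and Eisenstein polynomial $Q\in\cO_F[u]$. Put $K'=K(\pi)$, where $\pi^2=\varpi$ in case (U) and $\pi=\varpi$ otherwise.

The Gram matrices of \S\ref{notation} define a form on $\underline V=\cO_F[v^{\pm1}]^n$. Via $v\mapsto\pi$ they define one on $(K')^n$. Let $\underline G$ over $\cO_F[u^{\pm1}]$ and $G_0$ over $K$ be the neutral components of the similitude groups, with multiplier $c$. In case (GL) both are $\mathrm{GL}_n$. Let $\cL$ be a self-dual chain of $\cO_{K'}$-lattices, which we may assume to be diagonal. A member $\La=\bigoplus\pi^{a_i}\cO_{K'}e_i$ lifts to $\uL=\bigoplus v^{a_i}\cO_F[v]e_i$, and $\uL/Q\uL=\La$.

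Let $\underline{\mathcal G}$ be the smooth affine $\cO_F[u]$-model of $\underline G$ attached to $\cL$ in \cite[Thm.~4.1, \S5]{PZ13} and \cite[Thm.~3.3.3]{Lev16}. Its base changes to $\cO_K$, $F\pot u$ and $k\pot u$ are the parahoric group schemes of the corresponding chains. It acts on each $\uL$. Indeed, the map to the affine scheme $\mathrm{GL}(\uL)$ is defined over $\cO_F[u^{\pm1}]$ and over $F\pot u$, hence outside codimension $2$ in the regular scheme $\underline{\mathcal G}$.

Let $\mathrm{Gr}$ be the ind-projective $\cO_F$-ind-scheme of $\underline{\mathcal G}$-torsors trivialized away from the divisor $Q=0$, cf.~\cite[\S4]{Lev16} and \cite[\S4.4]{HR20}. Its generic fiber is the affine Grassmannian of $G=\mathrm{Res}_{K/F}G_0$. Let $\mu$ be a geometric cocharacter of $G$, whose conjugacy class is defined over $E/F$. The local model $M_\mu$ is the closure in $\mathrm{Gr}\otimes\cO_E$ of the Schubert variety $\mathrm{Gr}^{\leq\mu}$. Put
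\[
c_\mu=\prod_{\psi\colon K\to\bar F}(u-\psi(\varpi))^{\langle c_\psi,\mu\rangle},\qquad
\delta_\mu=\prod_{\psi\colon K'\to\bar F}(v-\psi(\pi))^{\langle\det_\psi,\mu\rangle}.
\]

Fix $N$ at least as large as the absolute values of the weights of $\mu$ on $(K')^n$, and let $\La^{(N)}=Q^{-N}\uL/Q^N\uL$. A point of $\mathrm{Gr}^{\leq\mu}$ transforms $\uL$ into a lattice between $Q^N\uL$ and $Q^{-N}\uL$. This gives a subspace of $\La^{(N)}$ of some fixed dimension $d'$. Let $W'_\La\subset\bigwedge^{d'}(\La^{(N)}\otimes\cO_E)$ be the saturated submodule whose generic fiber is the span of the Pl\"ucker lines of these subspaces.

\begin{dfn}\label{functor}
For an $\cO_E$-algebra $R$, let $N_\mu(R)$ be the set of families of projective $R[v]$-modules $Q^N\uL_R\subset\cE_\La\subset Q^{-N}\uL_R$, $\La\in\cL$, with the following properties:
\begin{enumerate}
\item[i)] $\cE_\La\subset\cE_{\La'}$ whenever $\La\subset\La'$, and $\cE_{\pi\La}=v\cE_\La$;
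\item[ii)] $\cE_{\La^\vee}=c_\mu\cE_\La^\vee$;
\item[iii)] $\det_{R[v]}\cE_\La=\delta_\mu\det_{R[v]}\uL_R$;
\item[iv)] $\bigwedge^{d'}_R(\cE_\La/Q^N\uL_R)\subset W'_\La\otimes R$.
\end{enumerate}
\end{dfn}

Projectivity of $\cE_\La$ is equivalent to $\cE_\La/Q^N\uL_R$ being an $R$-direct summand of $\La^{(N)}_R$. So $N_\mu$ is a closed subscheme of a finite product of Grassmannians. The lattices attached to points of the reduced scheme $\mathrm{Gr}^{\leq\mu}$ satisfy these closed conditions. Since $M_\mu$ is flat, we obtain a morphism $M_\mu\to N_\mu$.

\subsection{The special fiber}
The geometric special fiber $X=M_\mu\otimes k$ is reduced by \cite[Thm.~4.2.7]{Lev16}, as $\pi_1(G_{0,\mathrm{der}})$ has order at most $2$. It is the admissible locus of $\mu$, a connected union of Schubert varieties, cf.~\cite[Thm.~2.3.5]{Lev16} and \cite[Thm.~B]{HR20}.

As in \cite{Go01}, we view $N_\mu\otimes k$ as a space of lattice chains in $V^\flat$. Over $k$ the elements $Q,c_\mu,\delta_\mu$ become powers of $v$, so its $k$-points are self-dual chains. Let $(L_\La)_{\La}$ be the chain attached to the Iwahori fixed point of $X$. Let $P_\La\subset H(k\rpot u)$ be the stabilizer of $L_\La$, and put $P=\bigcap_\La P_\La$. By \cite[\S6]{PR08}, the reduced connected component of $\mathrm{Gr}\otimes k$ containing $X$ is $\Fl_P$. In particular $X\to N_\mu\otimes k$ is a closed immersion, cf.~\S\ref{notation}.

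Let $X_\La$ be the image of $X$ under $\mathrm{pr}_\La\colon\Fl_P\to\Fl_{P_\La}$. It is the admissible locus for the self-dual chain generated by $\La$, and hence the geometric special fiber of the local model for that chain.

\begin{lem}\label{span}
The linear span of $X_\La$ is $W'_\La\otimes k$.
\end{lem}
\begin{proof}
The span is contained in $W'_\La\otimes k$ by condition iv). Theorem A and semicontinuity on the local model with special fiber $X_\La$ give
\[
\dim\mathrm{span}(X_\La)=h^0(X_\La,\cD)\geq h^0(\mathrm{Gr}^{\leq\mu},\cD)\geq\mathrm{rank}\,W'_\La .\qedhere
\]
\end{proof}

\begin{lem}\label{vertexwise}
For every Schubert variety $S\supset X$, we have $X=S\cap\bigcap_\La\mathrm{pr}_\La^{-1}(X_\La)$ as schemes.
\end{lem}
\begin{proof}
The maps $\mathrm{pr}_\La$ are smooth, so the right hand side is an intersection of unions of Schubert varieties. It is therefore reduced. On points we use the theorem of Haines and He \cite{HH17}: a double coset is admissible for a facet if and only if its image is admissible for each vertex of the facet. It remains to note that each vertex of the facet of $P$ is a vertex of the facet of some $P_\La$. If the alcoves are simplices, this follows from $P=\bigcap P_\La$. The only other case is split $\mathrm{SO}_4$. There, either $P=P_\La$ for some $\La$, or the facet of $P$ is an edge, and the assertion is again clear.
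\end{proof}

\subsection{Proof of Theorem B}\label{proofB}
We first show that $X\to N_\mu\otimes k$ is an isomorphism. Let $R$ be an Artinian local $k$-algebra, and let $\cE_\bullet\in N_\mu(R)$. We have to show that $\cE_\bullet\in X(R)$.

By Lemma \ref{span}, the Pl\"ucker line of $\cE_\La$ lies in $\mathrm{span}(X_\La)\otimes R$. If $H=1$, then $X_\La$ is a point, so $\cE_\La=L_\La\otimes R$ and we are done. This covers case (O) with $n=2$.

In general, Lemma \ref{components} shows that the reduction of $\cE_\bullet$ lies in $\Fl_P(k)$. By conditions i)--iii) and Lemma \ref{deform}, $\cE_\bullet$ comes from an $R$-point of $\Fl_P$. By Proposition \ref{facts} i), this point lies in a Schubert variety $S\supset X$. Theorem A shows that its image under each $\mathrm{pr}_\La$ lies in $X_\La(R)$. So it lies in $X(R)$ by Lemma \ref{vertexwise}.

Thus $M_\mu\to N_\mu$ is a morphism of proper $\cO_E$-schemes which is an isomorphism on special fibers. By Nakayama's lemma it is a closed immersion, say with ideal sheaf $\mathcal J$. As $M_\mu$ is flat, $\mathcal J\otimes k$ is the ideal of $X$ in $N_\mu\otimes k$, which is zero. So the support of $\mathcal J$ misses the special fiber, and $\mathcal J=0$ by properness.\qed

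\section{Local models of PEL type}\label{sec6}

\subsection{The basic cases}\label{basic}
Keep the notation of \S\ref{setup}. Assume that $\mu$ has weights $0,1$ and, if a form is present, that $c_\mu=Q$. The associated naive local model classifies $\cO_{K'}$-stable direct summands $\cF_\La\subset\La\otimes_{\cO_F}R$ which are compatible with inclusions, periodicity and duality and satisfy the determinant condition. Duality may be formulated with $\phi$ itself, because $\mathrm{Hom}_{\cO_F}(\cO_{K'},\cO_F)$ is free of rank one over $\cO_{K'}$.

Let $\cE_\La\subset\uL_R$ be the preimage of $\cF_\La$. Then condition i) of Definition \ref{functor} holds. The equality $\cF_{\La^\vee}=\cF_\La^\perp$ means $\cE_{\La^\vee}=Q\cE_\La^\vee$, which is ii). The determinant condition implies that $\pi$ has characteristic polynomial $\delta_\mu$ on $\uL_R/\cE_\La$. This polynomial generates the Fitting ideal of $\uL_R/\cE_\La$ over $R[v]$, which gives iii).

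Finally, the linear embedding $\bigwedge^d\La\to\bigwedge^{d'}\La^{(N)}$ of Pl\"ucker spaces is split injective, and it identifies $X_\mu$ with $\mathrm{Gr}^{\leq\mu}$. So it identifies $W_\La$ with $W'_\La$, and \eqref{P} is equivalent to iv). By Theorem B, we obtain a closed immersion
\begin{equation}\label{embed}
M^\Pl\hookrightarrow N_\mu=M_\mu .
\end{equation}

\subsection{Proof of the Main Theorem}
Consider an arbitrary PEL datum. The formation of $W_\La$ and the assertions of the theorem are compatible with finite extensions of $E$. We use the usual reduction by Morita equivalence, cf.~\cite[Appendix to Ch.~3]{RZ96}, and keep track of \eqref{P}.

Choose an unramified extension $F/\Q_p$ such that each simple factor of $B\otimes F$ is a matrix algebra over a totally ramified extension $K'$ of $F$, and enlarge $E$ so that it contains $F$. The order $\cO_B\otimes\cO_F$ is hereditary. Write $1=\sum_\alpha\varepsilon_\alpha$ as a sum of orthogonal primitive idempotents of this order. For a point of $M^\nv$ we get decompositions
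\[
\La\otimes_{\Z_p}\cO_F=\bigoplus_\alpha\La_\alpha,\qquad \cF_\La=\bigoplus_\alpha\cF_{\La,\alpha}.
\]

Within one simple factor, the indecomposable projective modules are permuted transitively by a generator of the radical of the corresponding factor of $\cO_B$. By periodicity of $\cL$, the lattices $\La_\alpha$ belonging to this factor therefore form a single chain of $\cO_{K'}$-lattices in the multiplicity space of $V\otimes F$. The $\cF_{\La,\alpha}$ form a compatible family of summands for this chain.

If the datum is of EL type, or if $*$ exchanges the factor with another one, we are in case (GL). In the second situation duality determines the data on the other factor. If $*$ preserves the factor, the multiplicity space carries an alternating, symmetric or ramified hermitian form for which the chain and the family are self-dual. After enlarging $F$ and scaling, this form is in normal form, since $p$ is odd. In this way $M^\nv$ embeds as a closed subscheme in a product of the naive local models of \S\ref{basic}, and $X_\mu$ becomes the product of their flag varieties $X_{\mu_i}$.

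The line $\bigwedge^d\cF_\La$ is the tensor product of the lines $\det\cF_{\La,\alpha}$. Applying this to the points of $X_\mu$ and saturating, we find $W_\La\subset\bigotimes_\alpha W_{\La_\alpha}$. A tensor product of rank one direct summands lies in $\bigotimes_\alpha(W_{\La_\alpha}\otimes R)$ only if each factor lies in $W_{\La_\alpha}\otimes R$. So \eqref{P} implies the Pl\"ucker condition for each of the basic factors. Together with \eqref{embed}, this gives a closed immersion
\[
M^\Pl\hookrightarrow\prod_iM_{\mu_i}.
\]
The target is flat with generic fiber $X_\mu$, and $M^\Pl$ contains $X_\mu$ by definition. Hence the immersion is an isomorphism. The target has smooth generic fiber and geometrically reduced special fiber, so it is normal by Serre's criterion.\qed

\begin{thebibliography}{MWY21}
\bibitem[BrKu]{BrKu} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.
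\bibitem[BT]{BT} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local I, II}, Bull. Soc. Math. France 112 (1984) and 115 (1987).
\bibitem[BK02]{BK02} J. Brundan and A. Kleshchev, \emph{Cartan determinants and Shapovalov forms}, Math. Ann. 324 (2002).
\bibitem[EM24]{EM24} A. Evseev and A. Mathas, \emph{Content systems and deformations of cyclotomic KLR algebras of type A and C}, Ann. Represent. Theory 1 (2024).
\bibitem[Fr81]{Fr81} I. Frenkel, \emph{Two constructions of affine Lie algebra representations and boson-fermion correspondence in quantum field theory}, J. Funct. Anal. 44 (1981).
\bibitem[G\"o01]{Go01} U. G\"ortz, \emph{On the flatness of models of certain Shimura varieties of PEL-type}, Math. Ann. 321 (2001).
\bibitem[G\"o03]{Go03} U. G\"ortz, \emph{On the flatness of local models for the symplectic group}, Adv. Math. 176 (2003).
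\bibitem[HH17]{HH17} T. Haines and X. He, \emph{Vertexwise criteria for admissibility of alcoves}, Amer. J. Math. 139 (2017).
\bibitem[HR20]{HR20} T. Haines and T. Richarz, \emph{The test function conjecture for local models of Weil-restricted groups}, Compos. Math. 156 (2020).
\bibitem[Ja03]{Ja03} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[KP81]{KP81} V. Kac and D. Peterson, \emph{Spin and wedge representations of infinite-dimensional Lie algebras and groups}, Proc. Nat. Acad. Sci. USA 78 (1981).
\bibitem[KK12]{KK12} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).
\bibitem[KLMW]{KLMW} V. Kreiman, V. Lakshmibai, P. Magyar and J. Weyman, \emph{On ideal generators for affine Schubert varieties}, in Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.
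\bibitem[Lev16]{Lev16} B. Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. 152 (2016).
\bibitem[LRVW]{LRVW} J. Louren\c{c}o, T. Richarz, E. Viehmann and T. Wedhorn, \emph{Moduli descriptions of v-sheaf local models}, arXiv:2610.17878.
\bibitem[Luo]{Luo} Y. Luo, \emph{On the moduli description of ramified unitary local models of signature $(n-1,1)$}, Math. Ann. (2025).
\bibitem[Ma88]{Ma88} O. Mathieu, \emph{Formules de caract\`eres pour les alg\`ebres de Kac--Moody g\'en\'erales}, Ast\'erisque 159--160 (1988).
\bibitem[MWY21]{MWY21} D. Muthiah, A. Weekes and O. Yacobi, \emph{On a conjecture of Pappas and Rapoport about the standard local model for $GL_d$}, J. Reine Angew. Math. 772 (2021).
\bibitem[Pa00]{Pa00} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000).
\bibitem[PR03]{PR03} G. Pappas and M. Rapoport, \emph{Local models in the ramified case I. The EL-case}, J. Algebraic Geom. 12 (2003).
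\bibitem[PR05]{PR05} G. Pappas and M. Rapoport, \emph{Local models in the ramified case II. Splitting models}, Duke Math. J. 127 (2005).
\bibitem[PR08]{PR08} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. 219 (2008).
\bibitem[PR09]{PR09} G. Pappas and M. Rapoport, \emph{Local models in the ramified case III. Unitary groups}, J. Inst. Math. Jussieu 8 (2009).
\bibitem[PRS13]{PRS13} G. Pappas, M. Rapoport and B. Smithling, \emph{Local models of Shimura varieties I. Geometry and combinatorics}, in Handbook of moduli III, Int. Press, 2013.
\bibitem[PZ13]{PZ13} G. Pappas and X. Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).
\bibitem[Ra87]{Ra87} A. Ramanathan, \emph{Equations defining Schubert varieties and Frobenius splitting of diagonals}, Publ. Math. IH\'ES 65 (1987).
\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.
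\bibitem[Sm15]{Sm15} B. Smithling, \emph{On the moduli description of local models for ramified unitary groups}, Int. Math. Res. Not. (2015).
\bibitem[Ya]{Ya} J. Yang, \emph{On the flatness of spin local models for split even orthogonal groups}, preprint.
\end{thebibliography}

\end{document}
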